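\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{teoU}{Theorem U}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\eps}{\varepsilon}
\newcommand{\gpe}{E^{\mathrm{GP}}}
\newcommand{\tfe}{E^{\mathrm{TF}}}
\newcommand{\gpf}{\mathcal E^{\mathrm{GP}}}
\newcommand{\B}{\mathcal B}
\newcommand{\Sa}{\mathcal S}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\Rf}{\mathcal R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\nn}{\mathfrak n}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The Abrikosov Lattice of a Rapidly Rotating\\ Bose-Einstein Condensate in a Flat Trap}
\author{Claude}
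\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the 2D Gross-Pitaevskii functional in a rotating disc, with coupling constant $1/\eps^2$ and angular velocity $\Omega$, as $\eps\to0$. For $|\log\eps|\lesssim\Omega\lesssim1/(\eps^2|\log\eps|)$, a range that contains all three critical speeds, we compute the ground state energy explicitly up to an error $o(\Omega)$. We also prove that, outside a set of vanishing mass, the zeros of every minimizer are simple and locally form a triangular lattice of explicit density. At velocities of the order of the third critical speed this density is not uniform, and the lattice fills an explicit ring inside the annular condensate. The sharp constant and the lattice structure use the recent theorem on the universal optimality of the triangular lattice. Without that theorem the expansion still holds with an error of at most $0.04\,\Omega$.
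\end{abstract}

\section{Introduction}

A rapidly rotating Bose-Einstein condensate is threaded by quantized vortices, which in experiments form a triangular lattice. A simple model in which this lattice can be followed from its creation to its disappearance is Gross-Pitaevskii (GP) theory in a flat trap \cite{FB}. If the coupling constant is $1/\eps^2$ with $\eps$ small, the model has three critical speeds. Vortices enter at $\Omega\approx2|\log\eps|$. A hole opens at the center at $\Omega\approx4/(\sqrt\pi\eps)$. The vortices leave the bulk at $\Omega\approx4/(3\pi\eps^2|\log\eps|)$.

The main theorem of Correggi, Rindler-Daller and Yngvason \cite{CDY} states that for $\Omega\sim1/\eps$ the ground state energy differs from the Thomas-Fermi (TF) energy by $O(\Omega|\log\eps|)$. Correggi and Yngvason \cite{CY} found the leading term of this difference. In the notation introduced below,
\begin{equation}\label{CY}
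\gpe=\tfe+\Lambda\Omega\,(1+o(1))\qquad\text{if }\ |\log\eps|\ll\Omega\ll\frac1{\eps^2|\log\eps|}.
\end{equation}
In this range the vorticity is uniform on large scales \cite{CY,CPRY}. Above the third critical speed the bulk has no vortices \cite{CRY}, and immediately below it they gather on a circle \cite{R}. Their distribution at a fixed fraction of that speed is left open in \cite{R}. For $\Omega\sim|\log\eps|$ see \cite{Se}, and \cite{CR} for homogeneous traps. None of these results detects a lattice, because the arrangement of the vortices affects the energy only at order $\Omega$. The calculation of the next order is one of the problems proposed in \cite{CDY}.

Here we determine all terms of the energy down to and including the order $\Omega$, and we deduce that the zeros of the minimizers crystallize. Both results hold uniformly from below the first critical speed to above the third.

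The closest earlier result is that of Sandier and Serfaty \cite{SS3} for a homogeneous superconductor. They express the corresponding term of the Ginzburg-Landau (GL) energy through the minimum of a renormalized Coulomb energy. Petrache and Serfaty \cite{PS} showed, by a heat kernel representation, that the triangular lattice attains this minimum if it is universally optimal. A proof of universal optimality has recently been given in \cite{O}. Muratov and Simon \cite{MS} have announced a direct proof for Coulomb charges on tori, with rigidity estimates, and uniqueness questions are studied in \cite{FP}. For consequences in the lowest Landau level regime, which is different from ours, see \cite{DS}.

We borrow the division by a density profile from \cite{LM}, the cost function of a vortex from \cite{CRY,CR}, the blow-up at a random point from \cite{SS3} and the heat kernel from \cite{PS}. The difficulty specific to the present problem is the inhomogeneous density. Near the third critical speed the condensate is only about $|\log\eps|^{1/2}$ vortex spacings wide. Freezing the density in a single lattice cell then produces an error much larger than the term to be computed. We avoid this with a lower bound for arbitrary Lipschitz weights (Lemma \ref{coarse}), which plays the role of the mass displacement of \cite{SS2}.

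The setting is that of \cite{CDY}. Let $\B(x,R)$ be the disc with center $x$ and radius $R$, and put $\B_R=\B(0,R)$. The GP functional is
\begin{equation}
\gpf[\Psi]=\int_{\B_1}\Big\{|\nabla_A\Psi|^2-\frac{\Omega^2r^2}{4}|\Psi|^2+\frac{|\Psi|^4}{\eps^2}\Big\},
\qquad \nabla_A=\nabla-iA,\quad A=\frac{\Omega r}2\,e_\vartheta .
\end{equation}
Its minimum over $\Psi\in H^1(\B_1)$ with $\|\Psi\|_2=1$ is $\gpe$. Dropping the kinetic term gives the TF functional, with minimum $\tfe$. (Unlike in \cite{CDY}, $\tfe$ includes the factor $\eps^{-2}$.) The TF minimizer is the density
\begin{equation}
\rho=[a]_+,\qquad a=\alpha+\beta r^2,\qquad\beta=\eps^2\Omega^2/8,
\end{equation}
where $\alpha$ is fixed by $\int\rho=1$. If $\eps\Omega>4/\sqrt\pi$, then
\begin{equation}\label{tvar}
\rho=\frac{2}{\pi\ell}\,[t]_+,\qquad t=1-\frac{1-r^2}{\ell},\qquad \ell=\frac4{\sqrt\pi\,\eps\Omega}.
\end{equation}
Throughout we fix arbitrary constants $c_0,C_0>0$ and assume
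\begin{equation}\label{range}
c_0|\log\eps|\le\Omega\le\frac{C_0}{\eps^2|\log\eps|}.
\end{equation}
We also set
\begin{equation}
\omega=1+\eps\Omega,\qquad\Lambda=\frac12\log\frac{\omega}{\eps^2\Omega}.
\end{equation}
Thus $\omega$ is the typical size of $\rho$, and $e^{\Lambda}$ is the typical ratio of the vortex spacing to the core radius.

Section 2 contains the results and their form in the different regimes. The proofs are in Section 3, and Section 4 lists some open questions.

\section{Main Results}

\subsection{Energy and Vortex Lattice}

The results involve a mean azimuthal velocity $v(r)$ in the rotating frame and the associated vorticity $m=\Omega+(rv)'/r$. To the accuracy we need, they minimize $\int\rho\,(v^2+\Lambda|m|)$. We define them by explicit formulas. The dividing point between the two cases has no physical meaning.

\smallskip\noindent\emph{Case I: $\Omega\le\eps^{-3/2}$.} If $\Omega>2\Lambda$, let $S\in(0,1)$ solve $1-S+S\log S=2\Lambda/\Omega$. Otherwise let $S=0$. Put
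\begin{equation}
v=-\frac{\Omega}{2r}\,[r^2-S]_+,\qquad m=\Omega\,\mathbf 1_{\{r^2<S\}}.
\end{equation}

\noindent\emph{Case II: $\Omega>\eps^{-3/2}$.} With $t$ and $\ell$ as in \eqref{tvar}, put
\begin{equation}
\lambda=\frac{4\Lambda}{\Omega\ell^2}=\frac\pi4\eps^2\Omega\Lambda,\qquad v=\frac{\Omega\ell}{2r}V(t),\qquad m=\Omega\,(1+V'(t)).
\end{equation}
If $\lambda\ge1/6$, then $V(t)=2/3-t$, so that $m=0$. If $\lambda<1/6$, define $t_1<1/2<t_2<1$ by
\begin{equation}\label{t12}
t_1=\sqrt{\frac{3\lambda}{2}},\qquad\frac{2t_2(1-t_2)^2(2+t_2)}{3(1+t_2^2)}=\lambda .
\end{equation}
The left side of the second equation decreases from $1/6$ to $0$ on $[1/2,1]$, so $t_2$ is well defined. Then $V$ is the continuous function that equals $\lambda/(2t)$ on $[t_1,t_2]$ and has slope $-1$ elsewhere. Hence
\begin{equation}\label{mring}
m=\Omega\Big(1-\frac{\lambda}{2t^2}\Big)\mathbf 1_{\{t_1<t<t_2\}}.
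\end{equation}

Two constants enter. The first is the core energy $\gamma$ of \cite{BBH}, defined by
\begin{equation}\label{gamma}
\min_{U=z/|z|\text{ on }\partial\B_T}\int_{\B_T}\Big\{|\nabla U|^2+\tfrac12(1-|U|^2)^2\Big\}=2\pi\log T+2\gamma+o(1),\qquad T\to\infty.
\end{equation}
For the second, let $\mathcal L_b\ni0$ be a triangular lattice of density $b/2\pi$. Let $\phi_b$ be the periodic solution with mean zero of $-\Delta\phi_b=2\pi\sum_{p\in\mathcal L_b}\delta_p-b$. By the Kronecker limit formula (see, e.g., \cite{SS3}),
\begin{equation}
h(b):=\lim_{y\to0}\big(\phi_b(y)+\log|y|\big)=h_0-\tfrac12\log b,\qquad h_0=\log\frac{4\pi^{3/2}}{\sqrt3\,\Gamma(1/3)^3}\approx-0.4022 .
\end{equation}
We put $\kappa=\gamma/\pi+\frac12\log2+h_0$, and use the convention $0\log0=0$.

\begin{teo}[Energy Asymptotics]\label{energy}
As $\eps\to0$, uniformly in the range \eqref{range},
\begin{equation}\label{main}
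\gpe=\tfe+\frac{\pi}{24}\eps^2\Omega^2|\log\eps|+\int_{\B_1}\rho\,\Big\{v^2+m\Big(\frac12\log\frac{\rho}{\eps^2m}+\kappa\Big)\Big\}+o(\Omega).
\end{equation}
\end{teo}

The second term is the kinetic energy of the profile $\sqrt\rho$ near the hole. It is $o(\Omega)$ unless $\Omega$ is of the order of the third critical speed.

\begin{teo}[Abrikosov Lattice]\label{lattice}
Fix $R>0$ and $0<\delta<1$, and let $\Psi$ be any GP minimizer. Call $x\in\B_1$ regular if there is a set $\mathcal L$ with the following properties.
\begin{enumerate}
\item If $m(x)>0$, then $\mathcal L$ is a rotated and translated triangular lattice of density $m(x)/2\pi$. If $m(x)=0$, then $\mathcal L$ is empty.
\item Every zero of $\Psi$ in $\B(x,R/\sqrt\Omega)$ lies within $\delta/\sqrt\Omega$ of $\mathcal L$.
\item For every $p\in\mathcal L\cap\B(x,R/\sqrt\Omega)$ the disc $\B(p,\delta/\sqrt\Omega)$ contains exactly one zero of $\Psi$. This zero is nondegenerate and has degree $+1$.
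\end{enumerate}
Then the integral of $\rho$ over the set of points that are not regular tends to $0$ as $\eps\to0$, uniformly in the range \eqref{range}.
\end{teo}

Besides classical GL theory, the proofs use the Gaussian case of \cite[Theorem 1.1]{O}.

\begin{teoU}[Universal Optimality \cite{O}]
Let $\mathcal C\subset\mathbb R^2$ be locally finite, and suppose that $N_R=\#(\mathcal C\cap\B_R)$ satisfies $N_R/|\B_R|\to1$. Then for every $c>0$
\[
\liminf_{R\to\infty}\frac1{N_R}\sum_{\substack{p,q\in\mathcal C\cap\B_R\\p\ne q}}e^{-c|p-q|^2}\ \ge\sum_{p\in\mathcal L_{2\pi}\setminus\{0\}}e^{-c|p|^2}.
\]
\end{teoU}

\begin{rem}[The Role of Theorem U]\label{remU}
The paper \cite{O} is a recent preprint, for whose main theorem a Lean formalization is reported. We use it as a black box, and only in Lemma \ref{stationary}. Without it our proof gives \eqref{main} with a remainder between $-0.04\,\Omega$ and $o(\Omega)$, which already improves \eqref{CY}. This is shown at the end of Section \ref{tech}. Theorem \ref{lattice} does need Theorem U.
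\end{rem}

\subsection{The Regime $|\log\eps|\ll\Omega\ll1/(\eps^2|\log\eps|)$}

Here the lattice fills the condensate except for thin layers.

\begin{cor}[Bulk and Boundary Terms]\label{bulk}
In the range of \eqref{CY},
\begin{equation}\label{bulkformula}
\gpe=\tfe+\Omega\Big(\kappa+\frac12\int_{\B_1}\rho\log\frac{\rho}{\eps^2\Omega}\Big)-\frac{4\pi}3\rho(1)\Lambda^{3/2}\Omega^{1/2}(1+o(1))+o(\Omega).
\end{equation}
In particular, if $\Omega=\Omega_0/\eps$ with $\Omega_0>0$ fixed,
\begin{equation}
\gpe=\tfe+\frac{\Omega_0|\log\eps|}{2\eps}+\frac{\Omega_0}{\eps}\Big(\kappa+\frac12\int_{\B_1}\rho\log\frac{\rho}{\Omega_0}\Big)+o(1/\eps).
\end{equation}
\end{cor}

The negative term in \eqref{bulkformula} comes from a vortex-free layer at the wall. It is $o(\Omega)$ exactly when $|\log\eps|^3\ll\Omega\ll1/(\eps^2|\log\eps|^3)$.

\subsection{The Regimes of the First and Third Critical Speeds}

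If $\Omega/|\log\eps|$ tends to a finite limit larger than $2$, the lattice has density $\Omega/2\pi$ and occupies the disc $r^2<S$.

If $\Omega=\Omega_1/(\eps^2|\log\eps|)$, then $\lambda\to\pi\Omega_1/8$. The threshold $\lambda=1/6$ is therefore the critical value $\Omega_1=4/(3\pi)$ of \cite{CRY,R}, where the angular velocity is written as $2\Omega$. For every smaller $\Omega_1$, Theorem \ref{lattice} and \eqref{mring} give the vortex distribution. The lattice occupies the ring $t_1<t<t_2$, with a vortex-free ring of comparable width on either side. Its density increases outwards, starting from $2/3$ of the value $\Omega/2\pi$. As $\lambda\uparrow1/6$ the ring shrinks to the circle $t=1/2$ found in \cite{R}.

\section{Proofs}

Constants $c,C>0$ may depend on $c_0$, $C_0$ and on parameters that are held fixed. We write $X\asymp Y$ if $cY\le X\le CY$. Let $\Sa=\{x\in\B_1:\rho>0\}$. The formula for $\rho$ and \eqref{range} give
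\begin{equation}\label{facts}
\begin{gathered}
\tfrac12|\log\eps|\le\Lambda\le|\log\eps|,\qquad\beta\le\omega^2\le C\Omega/\Lambda,\qquad \eps^{-2}\omega=\Omega e^{2\Lambda},\\
\rho\le\rho(1)\asymp\omega,\qquad|\Sa|\asymp1/\omega,\qquad|\{0<\rho<\theta\omega\}|\le C\theta/\omega\quad(\theta>0).
\end{gathered}
\end{equation}
For normalized $\Psi$, completing the square gives
\begin{equation}\label{square}
\gpf[\Psi]-\tfe=\int_{\B_1}\Big\{|\nabla_A\Psi|^2+\eps^{-2}(|\Psi|^2-\rho)^2+2\eps^{-2}[-a]_+|\Psi|^2\Big\}.
\end{equation}
Formula \eqref{main} reads $\gpe=E_0+Z+o(\Omega)$, where
\[
E_0=\tfe+\frac\pi3\beta|\log\eps|+\int\rho\,(v^2+\Lambda m),\qquad Z=\int\rho\,m\Big(\frac12\log\frac{\rho\,\Omega}{\omega m}+\kappa\Big)=O(\Omega).
\]

\subsection{Reduction to a Weighted GL Functional}

Put $\rho_0=\Lambda^{-10}\omega$. The function $\sigma$ in the next lemma measures the energy gained by placing a vortex in the mean flow. Where $m>0$ this gain compensates the leading cost of the vortex.

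\begin{lem}[Energy Gain of a Vortex]\label{gain}
There is a radial Lipschitz function $\sigma$ with $0\le\sigma\le\rho$, vanishing at $r=1$ and on $\{\rho\le\rho_0\}$, such that
\begin{gather}
\rho|v|+\Lambda|\sigma'|\le C\rho\sqrt{\Lambda\Omega},\qquad\rho-\sigma\le2\rho_0\ \text{ on }\operatorname{supp}m,\label{sig1}\\
\int_\Sa\frac{|2\rho v-\Lambda\sigma'|^2}{\rho}\le C\Omega\Lambda^{-9}.\label{sig2}
\end{gather}
\end{lem}

\begin{proof}
\emph{Case I.} Since $(1-S)^2/2\le1-S+S\log S\le2\Lambda/\Omega$, we have $|v|\le\sqrt{\Lambda\Omega}$. Let $f(r)=2\Lambda^{-1}\int_r^1|v|$. By the definition of $S$ we have $f\le1$, with equality on $\operatorname{supp}m$. Take $\sigma=f\,[\rho-\rho_0]_+$. Then
\[
2\rho v-\Lambda\sigma'=2v\min(\rho,\rho_0)-\Lambda f\rho'\mathbf 1_{\{\rho>\rho_0\}}.
\]
The claims follow from $|\rho'|\le\eps^{1/4}\omega\sqrt\Omega$ and $\int_{\{\rho>\rho_0\}}\rho'^2/\rho\le C\beta\log\Lambda\le C\eps^{1/2}\Omega\log\Lambda$.

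\emph{Case II.} Let $f(t)=2\lambda^{-1}\int_0^tsV(s)\,ds$. If $\lambda\ge1/6$, then $f=2t^2(1-t)/(3\lambda)$. If $\lambda<1/6$, then $t-f$ equals
\[
t\Big(1-\frac t{t_1}\Big)^2\ \text{ on }[0,t_1],\qquad0\ \text{ on }[t_1,t_2],\qquad(t-t_2)^2\Big(\frac{2t+t_2}{3\lambda}-\frac1{2t_2}\Big)\ \text{ on }[t_2,1].
\]
In both cases $f\le t$ and $f(1)=0$, the latter by \eqref{t12}. Since $V$ decreases, $f$ first increases and then decreases, so $f\ge0$. By \eqref{t12} we also have $|V|\le C\sqrt\lambda$ on $[0,1]$. Hence $|f'|\le Ct/\sqrt\lambda$ and $f\le Ct^2/\sqrt\lambda$.

Take $\sigma=\rho(1)f(t)\min(1,[\rho/\rho_0-1]_+)$. Since $\ell\sqrt\lambda=2\sqrt{\Lambda/\Omega}$, we obtain \eqref{sig1}. On $\{\rho>2\rho_0\}$ we have $\Lambda\sigma'=2r^2\rho v$ and $1-r^2\le C\eps^{1/2}$. On the rest of $\Sa$ we use \eqref{sig1}. This gives \eqref{sig2}.
\end{proof}

Let $n(r)=rv+\Omega r^2/2$ and $B=A+ve_\vartheta=(n/r)e_\vartheta$, so that $\curl B=m$. For $|u|\le1$ and $0\le\eta\le1/2$ define
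\[
j=\operatorname{Im}(\bar u\nabla_Bu),\qquad\mu=\curl j+\curl B,\qquad e_\eta=|\nabla_Bu|^2+(1-\eta)\eps^{-2}\rho\,(1-|u|^2)^2 .
\]
The vorticity $\mu$ is gauge invariant. Put $\tau=\omega(\eps/\Lambda)^{1/3}$ and $\D=\{x\in\B_1:\rho>\tau\}$. For $u$ defined on $\mathcal A=\Sa$ or $\mathcal A=\D$, set
\[
\Rf_\eta[u]=\int_{\mathcal A}\big\{\rho\,e_\eta-\Lambda\sigma\mu\big\}.
\]

\begin{lem}[Reduction]\label{reduction}
\emph{(i)} Let $u\in H^1(\Sa)$ satisfy $|u|\le1$, $\int_\Sa\rho e_0\le C\Lambda\Omega$ and $|\{|u|<1\}|\le\Lambda^{13}e^{-2\Lambda}|\Sa|$. Then $\gpe\le E_0+\Rf_0[u]+o(\Omega)$.

\emph{(ii)} Suppose that $\gpe\le\tfe+C\Lambda\Omega$, and let $\Psi$ be a minimizer. Put $u=\Psi/\max(\sqrt\rho,|\Psi|)$ on $\D$ and $\mathcal P=\eps^{-2}\int_\D(|\Psi|^2-\rho)^2$. Then $\int_\D\rho e_0\le C\Lambda\Omega$, and for $0<\eta\le1/2$
\begin{equation}\label{redlow}
\gpe\ge E_0+\Rf_\eta[u]+(\eta-\Lambda^{-1/2})\mathcal P-o(\Omega).
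\end{equation}
\end{lem}

\begin{proof}
We need two identities. First, $|\nabla_Au|^2=|\nabla_Bu|^2+2ve_\vartheta\cdot j+v^2|u|^2$, and integration by parts gives $\int\sigma'e_\vartheta\cdot j=-\int\sigma(\mu-m)$. Suppose that $\int_{\mathcal A}\rho e_0\le C\Lambda\Omega$. By \eqref{sig2} and Schwarz's inequality, replacing $2\rho v$ by $\Lambda\sigma'$ in the cross term costs $O(\Omega\Lambda^{-4})$. By \eqref{sig1}, $\Lambda\int(\rho-\sigma)m=o(\Omega)$ and
\[
\int_{\mathcal A}\rho v^2(1-|u|^2)\le C\Lambda\Omega\,(|\Sa|\eps^2\Lambda\Omega)^{1/2}=o(\Omega).
\]
Also $\int_{\Sa\setminus\D}\rho v^2=o(\Omega)$. Hence
\begin{equation}\label{split}
\int_{\mathcal A}\Big\{\rho|\nabla_Au|^2+(1-\eta)\eps^{-2}\rho^2(1-|u|^2)^2\Big\}=\int\rho\,(v^2+\Lambda m)+\Rf_\eta[u]+o(\Omega).
\end{equation}
Second, taking $a$ as the variable of integration,
\begin{equation}\label{profile}
\int_\D|\nabla\sqrt\rho|^2=\pi\beta\int r^2\,\frac{da}a=\frac\pi3\beta|\log\eps|+o(\Omega).
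\end{equation}
Indeed, in Case I both sides are $o(\Omega)$. In Case II, $a$ runs from $\tau$ to $\rho(1)$, $r^2=1+O(\eps^{1/2})$ and $\beta\log\Lambda=o(\Omega)$.

(i) Let $g\ge0$ with $g^2=\rho\min(1,\rho/\tau)$, and insert $gu$ in the right side of \eqref{square}. We have
\[
|\nabla_A(gu)|^2\le\rho|\nabla_Au|^2+|\nabla g|^2+2g|\nabla g|\,\big|\nabla|u|\big|.
\]
Since $|\nabla g|^2\le4\beta^2/\tau$, the integral of $|\nabla g|^2$ over $\{|u|<1\}$ is $O(\eps^{1/2}\Omega)$. So the last term contributes $o(\Omega)$.

The layer $\Sa\setminus\D$ is empty unless $\eps\Omega\ge1$, in which case $e^{2\Lambda}\le2/\eps$. It contributes $O(\beta)$ to $\int|\nabla g|^2$. To the potential term it contributes at most $C\eps^{-2}\tau^3/\omega^2\le C\Omega/\Lambda$.

The mass defect $\delta=1-\|gu\|_2^2$ is at most $C\eps^{2/3}\mathbf 1_{\{\eps\Omega\ge1\}}+C\Lambda^{13}e^{-2\Lambda}$. Therefore $\eps^{-2}\omega\delta^2\le C\eps^{1/3}\Omega$. All terms of \eqref{square} are $O(\Lambda\Omega)$, so normalizing $gu$ changes them by $o(\Omega)$. Now apply \eqref{split} and \eqref{profile}.

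(ii) Let $X=\nabla a/(2a)$ on $\D$ and $X=[a]_+\nabla a/(2\tau^2)$ elsewhere. This field is Lipschitz and points outwards on $\partial\B_1$. On $\D$ we have
\[
|\nabla_A\Psi-X\Psi|^2=\rho\,|\nabla_A(\Psi/\sqrt\rho)|^2\ge\rho|\nabla_Au|^2.
\]
Expanding $\int_{\B_1}|\nabla_A\Psi-X\Psi|^2$ and integrating by parts, we get
\[
\int_{\B_1}|\nabla_A\Psi|^2\ge\int_\D\rho|\nabla_Au|^2+\int_{\B_1}Y|\Psi|^2,\qquad Y=-\operatorname{div}X-|X|^2 .
\]
The function $Y$ vanishes outside $\Sa$ and satisfies $|Y|\le C\beta/(a+\tau)+C\beta^2/(a+\tau)^2$. On $\D$ we have $Y\rho=|\nabla\sqrt\rho|^2-2\beta$. It follows that
\[
\int Y\rho=\int_\D|\nabla\sqrt\rho|^2+O(\beta),\qquad\eps^2\int Y^2\le C\eps^2\Big(\frac\beta\tau+\frac{\beta^3}{\tau^3}\Big)\le C\beta .
\]
Consequently
\[
\int Y|\Psi|^2\ge\int_\D|\nabla\sqrt\rho|^2-\Lambda^{-1/2}\eps^{-2}\int(|\Psi|^2-\rho)^2-C\Lambda^{1/2}\beta,
\]
and $\Lambda^{1/2}\beta=o(\Omega)$. Insert this in \eqref{square} and use $(|\Psi|^2-\rho)^2\ge\rho^2(1-|u|^2)^2$. Together with $|v|\le C\sqrt{\Lambda\Omega}$ this gives the bound on $\int_\D\rho e_0$. Then \eqref{split} and \eqref{profile} give \eqref{redlow}.
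\end{proof}

\emph{From now on lengths are measured in units of $\Omega^{-1/2}$}, unless stated otherwise. We keep the same letters, and the values of $\Rf_\eta$ and $Z$ are unchanged. In these units $\curl B=b:=m/\Omega$ and $n'=rb$. Moreover
\begin{equation}\label{scaled}
\begin{gathered}
e_\eta=|\nabla_Bu|^2+\frac{(1-\eta)e^{2\Lambda}\rho}{\omega}(1-|u|^2)^2,\qquad Z=\int\rho\,b\Big(\frac12\log\frac{\rho}{\omega b}+\kappa\Big),\\
|\nabla\rho|\le C\omega\Lambda^{-1/2},\qquad|\nabla\sigma|\le C\rho\Lambda^{-1/2},\qquad|\Sa|\asymp\Omega/\omega\ge c\sqrt{\Lambda\Omega}.
\end{gathered}
\end{equation}
The support of $b$ is a set $r_-\le r\le r_+$, possibly empty. There $b$ is nondecreasing in $r$, $2/3\le b\le1$ and $|\nabla b|\le C\Lambda^{-1/2}$. By \eqref{sig1} this support is at distance at least $c\sqrt\Lambda$ from the wall. We call a set \emph{negligible} if its area is $o(|\Sa|)$. A neighborhood of fixed width of any circle in the trap is negligible.

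\subsection{Upper Bound}

\begin{pro}[Energy Upper Bound]\label{upper}
$\gpe\le E_0+Z+o(\Omega)$.
\end{pro}

\begin{proof}
\emph{Vortex positions.} We place the vortices on concentric circles, which we call rows. A row of a triangular lattice of density $b/2\pi$, bent into a circle of radius $r$, has $N(r)=r(\sqrt3\pi b(r))^{1/2}$ points.

Let $n_0=\lceil n(r_-)\rceil$. (If $b\equiv0$, then $n$ is constant, $n_0=\lceil n\rceil$, and there are no rows.) As long as $n_{k-1}<\lfloor n(r_+)\rfloor$, proceed as follows.
\begin{itemize}
\item Define $s_{k-1}\ge r_-$ by $n(s_{k-1})=n_{k-1}$.
\item Let $q$ be the least number $(1+\Lambda^{-1/4})^i$, $i=0,1,\dots$, with $q\ge N(s_{k-1})$.
\item Set $N_k=\min(\lceil q\rceil,\lfloor n(r_+)\rfloor-n_{k-1})$ and $n_k=n_{k-1}+N_k$.
\item Define $r_k$ by $n(r_k)=(n_{k-1}+n_k)/2$.
\end{itemize}
For all rows but the last, $N_k\asymp r_k$ and $r_k-s_{k-1}\asymp s_k-r_k\asymp1$. For the last row $1\le N_k\le Cr_k$. In complex notation put
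\[
\varphi=\arg\Big[z^{n_0}\prod_k\big(z^{N_k}-(-1)^kr_k^{N_k}\big)\Big],\qquad J=\nabla\varphi-B .
\]
The vortices are the zeros $p$ of the product over $k$. The discs $\B(p,c_1)$ are disjoint for some fixed $c_1>0$.

\emph{The current.} Let $\bar n(r)=n_0+\sum_{r_k<r}N_k$. Then
\[
J=\sum_kJ_k+\frac{\bar n-n}{r}\,e_\vartheta,\qquad J_k=\nabla\arg\big(1-(-1)^k(z/r_k)^{\pm N_k}\big),
\]
with the upper sign for $r<r_k$ and the lower sign for $r>r_k$. The term with $\bar n-n$ is bounded on $\Sa$. With $q_k=\max(r/r_k,r_k/r)$ we have $|J_k|\le N_k/(r(q_k^{N_k}-1))$. Expanding $q_k^{N_k}$ binomially gives $|J_k|\le|r-r_k|^{-1}$ for every row, and $|J_k|\le C|r-r_k|^{-2}$ for all rows but the last.

Near its own row, $J_k$ differs by $O(N_k/r_k)$ from $\nabla\arg(z-p)$, where $p$ is the nearest vortex of the row. To see this, write $z=pe^\zeta$ and use that $(1-e^{-\zeta})^{-1}-\zeta^{-1}$ is bounded for $|\operatorname{Im}\zeta|\le\pi$. Thus $J-\nabla\arg(z-p)$ is bounded on $\B(p,c_1)$, and $J$ is bounded elsewhere in $\Sa$. Therefore
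\begin{equation}\label{Theta}
\Theta(y):=|J|^2-\sum_p\frac{\mathbf 1_{\B(p,c_1)}}{|y-p|^2}\quad\text{satisfies}\quad|\Theta|\le C+C\sum_p\frac{\mathbf 1_{\B(p,c_1)}}{|y-p|}.
\end{equation}

The function $N(r)\asymp r$ is increasing. Hence the radii at which $N_k$ changes have sum at most $C\Lambda^{1/4}\sqrt\Omega=o(|\Sa|)$. So, outside a negligible set, the distance of a point of $\Sa$ from these circles, from the circles $r=r_\pm$ and from the origin tends to infinity. Take a sequence of such points along which $b$ converges, and translate them to the origin. If $b=0$, the bounds above show that $J\to0$ locally.

If $b>0$, the nearby rows straighten along a subsequence. They are staggered, their spacing tends to $(4\pi/(\sqrt3b))^{1/2}$, and their distance tends to $\sqrt3/2$ times that spacing. The vortices thus converge to a copy of $\mathcal L_b$. The distant rows contribute uniformly little to $J$. So, away from the vortices, $J$ converges locally uniformly to a lattice periodic field with divergence zero and curl $2\pi\sum\delta_p-b$. This field has mean zero, because each $J_k$ averages to zero on circles and each row sits at the midpoint of its interval of $n$. It is therefore the corresponding copy of $-\nabla^\perp\phi_b$, where $\nabla^\perp=(-\partial_2,\partial_1)$. By Green's formula the limit of $\Theta$ has mean value
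\begin{equation}\label{meanTheta}
b\,\big(h(b)-\log c_1\big).
\end{equation}

\emph{Cores and energy.} Let $U$ be a minimizer in \eqref{gamma} with $T=\Lambda$, so that $|U|\le1$. Define $\xi_p>0$ by $\xi_p^2=\omega e^{-2\Lambda}/(2\max(\rho(p),\rho_0))$. Set
\[
u=e^{i\varphi-i\arg(z-p)}\,U\big((z-p)/\xi_p\big)\ \text{ on }\B(p,\Lambda\xi_p),\qquad u=e^{i\varphi}\ \text{ elsewhere}.
\]
The cores have radius at most $\Lambda^6e^{-\Lambda}$. Only $O(\Omega/\omega)$ of the discs $\B(p,c_1)$ meet $\Sa$, so an error $o(\omega)$ per vortex is admissible. By \eqref{scaled}, replacing $\rho$ by $\rho(p)$ in the cores and in the integral of $\rho/|y-p|^2$ is such an error. Hence
\[
\int_\Sa\rho e_0\le\int_\Sa\rho\,\Theta+\sum_p\rho(p)\Big[2\pi\log\frac{c_1}{\xi_p}+2\gamma\Big]+o(\Omega)\le C\Lambda\Omega.
\]
The vorticity $\mu$ is supported in the cores. In each it has integral $2\pi$ and total variation at most $C\Lambda$. By \eqref{sig1}, $\Lambda\int\sigma\mu=2\pi\Lambda\sum_p\rho(p)+o(\Omega)$. Thus
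\[
\Rf_0[u]\le\int_\Sa\rho\,\Theta+\sum_p\rho(p)\Big[2\pi\log c_1+2\gamma+\pi\log\frac{2\rho(p)}\omega\Big]+o(\Omega).
\]
By \eqref{Theta}, every unit disc contributes $O(\omega)$ to the right side. We average over translates of a disc of radius $R$, and let first $\eps\to0$ and then $R\to\infty$. The local convergence, \eqref{meanTheta} and dominated convergence show that the right side equals
\[
\int\rho\,b\Big[h(b)+\frac\gamma\pi+\frac12\log\frac{2\rho}\omega\Big]+o(\Omega)=Z+o(\Omega).
\]
Lemma \ref{reduction}(i) completes the proof.
\end{proof}

\subsection{Lower Bound}

We first state three lemmas, which are proved in Section \ref{tech}. For a constant $\xi>0$ write
\[
e^\xi=|\nabla_Bu|^2+\frac{(1-|u|^2)^2}{2\xi^2}.
\]
In this discussion $u$ and $B$ are Lipschitz, with $|u|\le1$ and $|\curl B|\le1$. After an arbitrarily fine mollification they may be taken smooth.

We use the vortex ball construction and the Jacobian estimate \cite[Theorems 4.1 and 6.1]{SS1} in the following form. Let $\V\subset\B_R$ be open, let $\xi$ be small, and suppose $E=\int_\V e^\xi\le|\log\xi|^{200}$. Let $\V_\xi$ be the set of points of $\V$ at distance more than $\xi$ from $\partial\V$. For each $\varrho\in[\xi^{1/5},1)$ there is a finite family of disjoint closed discs, of total radius $\varrho$, covering $\V_\xi\cap\{|u|\le1/2\}$. The families increase with $\varrho$. Let $p_i$ be the centers. Let $d_i$ be the degree of $u$ on the boundary of the $i$-th disc if that disc lies in $\V_\xi$, and $d_i=0$ otherwise. Then $N=\sum|d_i|$ satisfies
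\begin{equation}\label{balls}
N\le\frac{C(1+E)}{|\log\xi|},\qquad E\ge2\pi N\Big(\log\frac{\varrho}{N\xi}-C\Big)-C .
\end{equation}
For $\varrho=\xi^{1/5}$ and every Lipschitz function $\psi$ vanishing outside $\V$,
\begin{equation}\label{jac}
\Big|\int\psi\mu-2\pi\sum d_i\psi(p_i)\Big|\le\xi^{1/6}\|\nabla\psi\|_\infty .
\end{equation}
Let $\|\cdot\|_R$ be the norm dual to $\|\nabla\psi\|_\infty$ on Lipschitz functions vanishing outside $\B_R$.

\begin{lem}[Weighted Lower Bound]\label{coarse}
Let $\U\subset\B_R$ be open and let $w\ge0$ be a Lipschitz function vanishing outside $\U$. On $\U$, assume that $w\le\bar w$, $|\nabla w|\le L$ and $|\nabla w|^2\le L\bar w$. Let $M\ge2$ satisfy $\int_\U e^\xi\le M\Lambda$ and $|\Lambda+\log\xi|\le\log M$. Then for large $\Lambda$
\[
\int_\U\big\{\bar w\,e^\xi-\Lambda w\mu\big\}\ge-C(R,L)\,M^{1/50}.
\]
\end{lem}

For a disc $D$, let $G_D$ be the Dirichlet Green function of $-\Delta$, and let $H_D(p)=\lim_{y\to p}(G_D(p,y)+\frac1{2\pi}\log|y-p|)$. We identify a locally finite set $\nu$ with its counting measure. Its Coulomb energy in $D$ with background $b$ is
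\[
\mathcal C_D(\nu,b)=4\pi^2\sum_{p\ne q}G_D(p,q)+4\pi^2\sum_pH_D(p)-4\pi b\sum_p\int_DG_D(p,\cdot)+b^2\iint_{D^2}G_D,
\]
where $p,q$ run over $\nu\cap D$. If $\nu$ is an atomic measure with integer weights that are not all equal to $+1$ in $D$, we put $\mathcal C_D=+\infty$.

Let $K(y)=c_R\min(1,[2-2|y|/R]_+)^2$, with $c_R$ chosen so that $\int K=1$. For $0<t<K(0)$ the set $D_t=\{K>t\}$ is a disc of radius between $R/2$ and $R$. Note that $\int|D_t|\,dt=1$ and $|\nabla K|^2\le CK$.

\begin{lem}[Sharp Local Lower Bound]\label{sharp}
Consider a sequence of data as in Lemma \ref{coarse}, with $\U=\B_R$, $\Lambda\to\infty$, and $M$ and $L$ bounded. Assume that
\[
2\gamma-2\pi(\Lambda+\log\xi)\to c_*,\qquad\|\mu-2\pi\nu\|_R\to0 .
\]
Assume also that $\curl B\to b$, $\bar w\to K$ and $w\to\theta K$ uniformly, with constants $b,\theta\in[0,1]$ such that $b=0$ if $\theta<1$. Then
\[
\liminf\int\big\{\bar w\,e^\xi-\Lambda w\mu\big\}\ge\int_0^{K(0)}\big\{c_*\nu(D_t)+\mathcal C_{D_t}(\nu,b)\big\}\,dt .
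\]
\end{lem}

\begin{lem}[Stationary Configurations]\label{stationary}
Let $\nu$ be a stationary ergodic simple point process of finite intensity $\nn$, and let $b\in[0,1]$. Put $\bar{\mathcal C}(R)=\Ex\,\mathcal C_{\B_R}(\nu,b)/|\B_R|$.

\emph{(i)} $\bar{\mathcal C}(R)\ge c\nn^2-C\nn$ for $R\ge10$, with universal constants.

\emph{(ii)} The excess $\Xi=\liminf_{R\to\infty}\bar{\mathcal C}(R)-b\,h(b)$ is nonnegative, and it is infinite unless $2\pi\nn=b$. If $\Xi=0$, then $\nu$ is almost surely a rotated and translated copy of $\mathcal L_b$, or empty if $b=0$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{energy}]
By Proposition \ref{upper}, Lemma \ref{reduction}(ii) applies and gives $\Rf_\eta[u]\le C\Omega$. It suffices to show that every sequence of parameters and minimizers with $\eps\to0$ has a subsequence along which \eqref{main} holds.

\emph{Localization.} Fix $\eta\in(0,1/2)$ and an integer $R\ge20$. For $x\in\mathbb R^2$ and $k\in\mathbb N$ define
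\begin{gather*}
\Phi(x)=\frac1\omega\int_\D K(y-x)\big\{\rho e_\eta-\Lambda\sigma\mu\big\}\,dy,\\
Q_k(x)=\frac1{\omega\Lambda}\int_{\B(x,k)\cap\D}\rho e_0,\qquad P_k(x)=\frac{e^{2\Lambda}}{\omega^2}\int_{\B(x,k)\cap\D}(|\Psi|^2-\rho)^2 .
\end{gather*}
Then
\[
\Rf_\eta[u]=\omega\int\Phi,\qquad\int Q_k\le Ck^2|\Sa|,\qquad\omega\int P_k=|\B_k|\,\mathcal P.
\]

Let $\U=\B(x,R)\cap\{\rho>\rho_0\}\cap\D$. If $\U$ is empty, then $\Phi(x)\ge0$. Otherwise let $\rho^*$ and $\rho_*$ be the supremum and infimum of $\rho$ on $\U$. We apply Lemma \ref{coarse} with
\begin{equation}\label{choice}
\begin{gathered}
\bar w=K(\cdot-x)\frac\rho{\rho^*},\qquad w=K(\cdot-x)\frac\sigma{\rho^*},\\
\xi^2=\frac{\omega e^{-2\Lambda}}{2(1-\eta)\rho_*},\qquad M=\frac{C\omega}{\rho_*}(1+Q_R).
\end{gathered}
\end{equation}
Its hypotheses follow from \eqref{scaled}, and $e^\xi\le e_\eta$ on $\U$. Either $\rho^*\le2\rho_*$, or $\rho^*\le C\omega\Lambda^{-1/2}$ while $\rho_*\ge\Lambda^{-10}\omega$. In both cases $\rho^*(\omega/\rho_*)^{1/50}\le C\omega$. Therefore
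\begin{equation}\label{unif}
\Phi\ge-C(1+Q_R)^{1/2}.
\end{equation}
By Schwarz's inequality, the integral of the negative part of $\Phi$ over a negligible set is $o(|\Sa|)$. Let $x$ be a random point, uniformly distributed in $\Sa$. Then $\Rf_\eta[u]\ge\omega|\Sa|\,(\Ex\Phi-o(1))$, and the negative part of $\Phi$ is uniformly integrable.

\emph{The limit.} Consider the joint law of
\begin{itemize}
\item $x/\sqrt\Omega$, $\rho(x)/\omega$, $\sigma(x)/\omega$ and $b(x)$;
\item the distance from $x$ to $\partial\Sa$ and to the circles $r=r_\pm$, with values in $[0,\infty]$;
\item the numbers $Q_k(x)\in[0,\infty)$ and $P_k(x)\in[0,\infty]$, $k\in\mathbb N$;
\item the function $\mu(x+\cdot)$, with $\mu$ extended by zero outside $\D$.
\end{itemize}
The last variable takes values in the separable completion of $L^1_{\rm loc}$ under the seminorms $\|\cdot\|_k$.

These laws are tight. Indeed, the $Q_k$ have bounded means, and $\rho(x)<\theta\omega$ has probability at most $C\theta$. Suppose that $\rho(x)\ge\theta\omega$, that $Q_k\le1/\theta$ and that $\B(x,k)\subset\D$. By \eqref{balls} and \eqref{jac}, $\mu(x+\cdot)/2\pi$ is then within $o(1)$, in $\|\cdot\|_k$, of an integer atomic measure of bounded mass. Such measures form a compact set.

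By the theorems of Prokhorov and Skorokhod we may pass to a subsequence and assume that all these variables converge almost surely. Denote the limits of $\rho(x)/\omega$, $\sigma(x)/\omega$ and $\mu(x+\cdot)$ by $\hat\rho$, $\hat\sigma$ and $2\pi\nu$, and the other limits by the same letters as before. They do not depend on $\eta$ or $R$. Almost surely $\hat\rho>0$, the distance tends to infinity, and $\nu$ is a locally finite integer atomic measure. By \eqref{sig1}, $b=0$ whenever $\hat\sigma<\hat\rho$. By \eqref{balls} and Fatou's lemma, $\Ex[\hat\rho\,|\nu|(\B_1)]<\infty$.

A fixed translation changes the law of $x$ by $o(1)$ in total variation. It changes $\rho(x)/\omega$ and $b(x)$ by $o(1)$ in probability. Hence the law of $(\hat\rho,b,\nu)$ is invariant under translations of $\nu$.

\emph{Conclusion.} Almost surely Lemma \ref{sharp} applies to \eqref{choice}, with $\theta=\hat\sigma/\hat\rho$ and $c_*=2\gamma+\pi\log(2(1-\eta)\hat\rho)$. It gives
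\begin{equation}\label{pathwise}
\liminf\Phi\ge\hat\rho\int_0^{K(0)}\big\{c_*\nu(D_t)+\mathcal C_{D_t}(\nu,b)\big\}\,dt .
\end{equation}
By \eqref{unif} and Fatou's lemma, $\Ex\liminf\Phi\le\liminf\Ex\Phi<\infty$. Since $R$ is arbitrary, $\nu$ is almost surely a simple point configuration.

Condition on the translation invariant events of $(\hat\rho,b,\nu)$. Then $\hat\rho$ and $b$ are constant, and $\nu$ is ergodic with a finite intensity $\nn$. The conditional expectation of the right side of \eqref{pathwise} is $\hat\rho c_*\nn$ plus $\hat\rho$ times an average of $\bar{\mathcal C}$ over radii in $[R/2,R]$. By Lemma \ref{stationary}(i) it is at least $-C\hat\rho(1+|\log\hat\rho|)^2\ge-C$, uniformly in $R$. So Fatou's lemma applies as $R\to\infty$, and Lemma \ref{stationary}(ii) yields
\[
\liminf\frac{\Rf_\eta[u]}{\omega|\Sa|}\ge\Ex\,\hat\rho\Big[b\Big(\frac12\log\frac{\hat\rho}b+\kappa\Big)+\frac b2\log(1-\eta)+\Xi\Big].
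\]
The first term on the right is the limit of $Z/(\omega|\Sa|)$. Combining this with \eqref{redlow} and Proposition \ref{upper}, we get for every $k$
\begin{equation}\label{final}
0\ge\liminf\frac{\gpe-E_0-Z}{\omega|\Sa|}\ge\Ex\,\hat\rho\Big[\frac b2\log(1-\eta)+\Xi\Big]+\eta\,\frac{\Ex P_k}{|\B_k|}.
\end{equation}
Since $\omega|\Sa|\asymp\Omega$, letting $\eta\to0$ proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{bulk}]
We use the original units. Here $d=\sqrt{\Lambda/\Omega}\ll1/\omega$. In both cases the vortex-free layer at the wall has width $d(1+o(1))$. In it $\rho=\rho(1)(1+o(1))$ and $v=-\Omega(r-1+d)+o(\Omega d)$. Compared with $v=0$ and $m=\Omega$, this layer changes the integral in \eqref{main} by
\[
2\pi\rho(1)\big(\tfrac13\Omega^2d^3-\Lambda\Omega d\big)(1+o(1))=-\tfrac{4\pi}3\rho(1)\Lambda\Omega d\,(1+o(1)).
\]
In Case II the region $t<t_2$ changes it by $O(\Lambda\Omega\lambda|\log\lambda|)$. This is of lower order, because $\sqrt\lambda\asymp\omega d\to0$. The second term of \eqref{main} is $o(\Omega)$.
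\end{proof}

\subsection{The Zeros of the Minimizer}

We use two facts about solutions of $-\Delta U=(1-|U|^2)U$ in $\mathbb R^2$ with $\int(1-|U|^2)^2<\infty$. By \cite{BMR}, $\frac12\int(1-|U|^2)^2=\pi d^2$, where $d\in\mathbb Z$ is the degree at infinity. By \cite{Mi}, if $|d|=1$, then $U$ is the radial vortex up to symmetries. In particular it then has exactly one zero, which is nondegenerate.

\begin{proof}[Proof of Theorem \ref{lattice}]
We continue with the subsequence of the previous proof. Letting $\eta\to0$ in \eqref{final} shows that $\Xi=0$ almost surely. So $\nu$ is a triangular lattice of density $b/2\pi$, or empty if $b=0$. Dividing \eqref{final} by $\eta$ before letting $\eta\to0$ gives
\begin{equation}\label{potbound}
\Ex P_k\le\tfrac12|\B_k|\,\Ex[\hat\rho b]=\pi\,\Ex[\hat\rho\,\nu(\B_k)].
\end{equation}
We show that this leaves room for only one zero per lattice point.

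In the original units the minimizer solves
\[
-\nabla_A^2\Psi+2\eps^{-2}(|\Psi|^2-a-\alpha')\Psi=0
\]
with Neumann boundary conditions, where $\alpha'$ is a Lagrange multiplier. Multiply by $\bar\Psi$, integrate, and use that \eqref{square} is $O(\Lambda\Omega)$. This gives $|\alpha'|\le C\omega\sqrt\Lambda\,e^{-\Lambda}$. The maximum principle for $|\Psi|^2$ then gives $|\Psi|^2\le C\omega$.

Return to the rescaled units and fix a typical outcome of the random sequence $x$. Translate $x$ to the origin and put $\xi^2=\omega e^{-2\Lambda}/(2\rho(x))$. Let $z_\eps$ be a bounded sequence of zeros of $\Psi$. By elliptic regularity, after a gauge transformation and along a subsequence, $\Psi(z_\eps+\xi\,\cdot)/\sqrt{\rho(x)}$ converges in $C^1_{\rm loc}$ to an entire solution $U$ with $U(0)=0$. The limits $P_k$ are finite by \eqref{potbound}, so $U$ has finite potential energy. Its degree $d$ is not zero, because $U(0)=0$. Hence, if $z_\eps$ stays in a compact subset of $\B_k$, it contributes at least $\pi\hat\rho\,d^2\ge\pi\hat\rho$ to $P_k$. The contributions of sequences whose mutual distances are much larger than $\xi$ add up.

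Let $p\in\nu$. By \eqref{jac}, the degrees of the vortex balls converging to $p$ sum to $1$. So $\Psi$ has degree $1$ on small circles around $p$ that avoid the balls, and there are zeros converging to $p$. It follows that $P_k\ge\pi\hat\rho\,\nu(\B_k)$. By \eqref{potbound}, equality holds almost surely for all $k$.

Consequently every blow-up at the zeros just found has $|d|=1$, and every other bounded sequence of zeros stays within $O(\xi)$ of them. By \cite{Mi} and the $C^1$ convergence, for small $\eps$ there is exactly one zero near each point of $\nu$ in a given bounded set, and there are no others. Each zero is nondegenerate, and its degree is that on the surrounding circle, namely $+1$.

A dilation by a factor tending to $1$ gives the lattice the density $b(x)/2\pi$. If the limit of $b(x)$ is $0$, then eventually $b(x)=0$. So almost surely $x$ is regular for small $\eps$. Thus the points of $\Sa$ that are not regular form a negligible set, and $\rho\le C\omega$ gives the claim.
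\end{proof}

\subsection{Technical Estimates}\label{tech}

\begin{proof}[Proof of Lemma \ref{coarse}]
We have $\int w\mu=\int w\curl B-\int\nabla^\perp w\cdot j$ and $|j|\le|\nabla_Bu|$. Schwarz's inequality therefore gives the lower bound $-C\Lambda^2$, which suffices if $M\ge\Lambda^{100}$.

Assume $M<\Lambda^{100}$. Take the discs of total radius $\xi^{1/5}$ in $\U$, and keep only the centers $p_i$ with $d_i\ne0$. By \eqref{balls}, $\sum|d_i|\le CM$.

\emph{Step 1.} Let $\V\subset\U$ be open and $\xi^{1/10}\le\delta\le1/2$. Suppose that every $p_i\in\V$ is at distance at least $\delta$ from $\partial\V$. We claim that $d_\V=\sum_{p_i\in\V}d_i$ satisfies
\begin{equation}\label{step1}
\int_\V e^\xi\ge2\pi|d_\V|\Big(\log\frac{\delta}{M\xi}-C\Big)-C .
\end{equation}
Take the discs of total radius $\delta/10$ in $\V$, with degrees $d_k'$. By \eqref{balls} it suffices to show that $|d_\V|\le\sum|d_k'|$.

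The images of these discs under $\dist(\cdot,\V^c)$ have total length at most $\delta/5$. So there is a function $\psi$ of $\dist(\cdot,\V^c)$ with values in $[0,1]$ and $|\nabla\psi|\le4/\delta$ that is constant on each disc, vanishes for distances up to $\delta/2$, and equals $1$ for distances from $\delta$ on. Apply \eqref{jac} to $\psi$, once in $\U$ and once in $\V$. The small discs of $\V$ lie in the large ones and degrees are additive. Hence $d_\V=\sum_k\psi_kd_k'+O(\xi^{1/6}/\delta)$, where $\psi_k$ is the value of $\psi$ on the $k$-th large disc. Since degrees are integers, the claim follows.

\emph{Step 2.} Put $\varrho=M^{-3}$ and $\mathcal N=\bigcup_i\B(p_i,\varrho)$. For $t>0$ let
\[
d(t)=\sum_{w(p_i)>t}d_i,\qquad\delta(t)=\min\Big(\varrho,\ \min_i\frac{|t-w(p_i)|}{L}\Big).
\]
Applying \eqref{step1} to $\V=\{w>t\}\cap\mathcal N$ with $\delta=\delta(t)$ gives
\begin{equation}\label{step2}
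\int_{\{w>t\}\cap\mathcal N}e^\xi\ge2\pi|d(t)|\Big(\Lambda-C\log M-10\log\frac{\varrho}{\delta(t)}\Big)-C .
\end{equation}
If $\delta(t)<\xi^{1/10}$, then \eqref{step2} still holds, because its right side is negative.

We have $\int\log(\varrho/\delta(t))\,dt\le CM\varrho$ and $|d(t)|\le CM$. Put $I=2\pi\sum d_iw(p_i)=2\pi\int d(t)\,dt$. Integrating \eqref{step2} over $0<t<\max w$ gives
\begin{equation}\label{inside}
\int_{\U\cap\mathcal N}w\,e^\xi\ge(\Lambda-C\log M)|I|-C .
\end{equation}

\emph{Step 3.} Let $\tilde w=\chi(w)$, where $\chi(0)=0$, $\chi'=0$ on the intervals $|t-w(p_i)|\le L\varrho$, and $\chi'=1$ elsewhere. Then $\nabla\tilde w=0$ on $\mathcal N$, $|\nabla\tilde w|\le|\nabla w|$ and $|\tilde w-w|\le CM\varrho$. By \eqref{jac},
\begin{equation}\label{outside}
|I|\le C+\Big|\int\tilde w\mu\Big|\le C+C\Big(\int_{\U\setminus\mathcal N}\bar w\,e^\xi\Big)^{1/2}.
\end{equation}
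Also $\Lambda\int w\mu=\Lambda I+o(1)$. From \eqref{inside} and \eqref{outside} we conclude that
\[
\int_\U\big\{\bar w\,e^\xi-\Lambda w\mu\big\}\ge c\,[\,|I|-C\,]_+^2-C|I|\log M-C\ge-C(\log M)^2 .\qedhere
\]
\end{proof}

For the next proof we quote the energy expansion for finitely many vortices \cite[Theorem 5.3]{AP}. Let $D$ be a disc, let $B=0$ and $\xi\to0$, and suppose that $\mu\to2\pi\sum d_i\delta_{p_i}$ in the dual Lipschitz norm on $D$. Here the $p_i\in D$ are distinct and the $d_i$ are nonzero integers. Then
\begin{multline}\label{AP}
\liminf\Big(\int_De^\xi-2\pi|\log\xi|\sum|d_i|\Big)\\
\ge\sum_i\big(2\gamma+4\pi^2H_D(p_i)\big)+4\pi^2\sum_{i\ne k}d_id_kG_D(p_i,p_k),
\end{multline}
and the left side is $+\infty$ unless all $|d_i|=1$.

\begin{proof}[Proof of Lemma \ref{sharp}]
Let $D\subset\B_R$ be a disc. Choose the gauge $B=\nabla^\perp\zeta$ in $D$, with $\zeta=0$ on $\partial D$. Then $\zeta\to-b\int_DG_D(\cdot,y)\,dy$ in $C^1(\bar D)$. Since $\|1-|u|^2\|_2\to0$, the vorticity computed with $B=0$ also tends to $2\pi\nu$. Moreover
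\[
\int_D|\nabla_Bu|^2=\int_D|\nabla u|^2+2\int_D\zeta\,(\mu-\curl B)-\int_D|B|^2|u|^2 .
\]
The sum of the last two terms converges to the two terms of $\mathcal C_D$ that contain $b$. Hence \eqref{AP} gives
\begin{equation}\label{disc}
\liminf\Big(\int_De^\xi-2\pi\Lambda\nu(D)\Big)\ge c_*\nu(D)+\mathcal C_D(\nu,b).
\end{equation}
If some weight of $\nu$ in $D$ is negative, the left side is $+\infty$, because $\nu(D)<|\nu|(D)$.

Take $p_i$, $d_i$ and $d(t)$ as in the previous proof. Along a subsequence realizing the lower limit, the $d_i$ are constant and the $p_i$ converge. By \eqref{jac},
\[
\int w\,(e^\xi-\Lambda\mu)=\int_0^{\max w}\Big(\int_{\{w>t\}}e^\xi-2\pi\Lambda d(t)\Big)dt+o(1).
\]
By \eqref{step2} the negative part of the integrand is bounded in $L^2(dt)$, so Fatou's lemma applies. For all but finitely many $t\in(0,\theta K(0))$, we eventually have $d(t)=\nu(D_{t/\theta})$, and $\{w>t\}\supset D_{t'}$ for any fixed $t'>t/\theta$. Use \eqref{disc} in $D_{t'}$ and let $t'\downarrow t/\theta$. This gives
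\[
\liminf\int w\,(e^\xi-\Lambda\mu)\ge\theta\int_0^{K(0)}\big\{c_*\nu(D_t)+\mathcal C_{D_t}(\nu,b)\big\}\,dt,
\]
where the right side is read as $0$ if $\theta=0$. For $\theta=1$ this proves the lemma.

Let $\theta<1$. If $\nu\ne0$ in $\B_R$, the remaining term $\int(\bar w-w)e^\xi$ tends to $+\infty$ by \eqref{AP}, while the other term is bounded below. If $\nu=0$ in $\B_R$, the claimed lower bound is $0$, because $b=0$, and it follows from the last display.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stationary}]
Let $k_s(z)=(4\pi s)^{-1}e^{-|z|^2/4s}$, and let $k_s^D$ be the Dirichlet heat kernel of $D=\B_R$. Put $G^T=\int_0^Tk_s\,ds$ and $G_D^T=\int_0^Tk_s^D\,ds$. Define their regular parts $H^T$ and $H_D^T(p)$ in the same way as $H_D$. Explicitly, $H^T=(\log4T-\gamma_{\rm E})/4\pi$, where $\gamma_{\rm E}$ is Euler's constant.

The kernel $G_D-G_D^T$ is continuous and positive definite, and $\int_DG_D^T(p,\cdot)\le T$. Therefore
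\begin{equation}\label{trunc}
\mathcal C_D\ge4\pi^2\sum_{p\ne q}G_D^T(p,q)+4\pi^2\sum_pH_D^T(p)-4\pi bT\nu(D)+b^2\iint_{D^2}G_D^T .
\end{equation}
Regard $G^T$ as a function of the distance. By the maximum principle for the heat equation,
\[
0\le G^T(|p-q|)-G_D^T(p,q)\le G^T(\dist(p,\partial D)).
\]
Since $G^T$ is integrable on $(0,\infty)$, it follows that $\Ex\sum_pH_D^T(p)\ge\nn\,(H^T|D|-C_TR)$.

(i) Take $T=1$. If $p$ and $q$ lie in a unit square at distance at least $2$ from $\partial D$, then $G_D^1(p,q)\ge G^1(\sqrt2)-G^1(2)>0$. The expected number of ordered pairs in such a square is at least $\nn^2-\nn$. There are at least $c|D|$ disjoint squares of this kind, and $G_D^1\ge0$. So (i) follows from \eqref{trunc}.

(ii) Let $\Pi$ be the pair measure of $\nu$, defined by
\[
\Ex\sum_{p\ne q}F(p,q)=\iint F(y,y+z)\,dy\,\Pi(dz).
\]
The kernel $G_D^T$ increases with $D$ to $G^T$. Hence \eqref{trunc} and monotone convergence give, for every $T$,
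\begin{equation}\label{Tbound}
\liminf_{R\to\infty}\bar{\mathcal C}(R)\ge T(2\pi\nn-b)^2+4\pi^2\Big[\int G^T\,d\Pi+\nn H^T-\nn^2T\Big].
\end{equation}
If $\nn=0$, then $\nu$ is empty and the claims follow. Let $\nn>0$ and $\mathcal L=\mathcal L_{2\pi\nn}$. By the ergodic theorem, almost surely $\nu$ has density $\nn$ in centered discs, and
\[
\frac1{|\B_R|}\sum_{p\in\nu\cap\B_R}\ \sum_{q\in\nu\setminus\{p\}}k_s(p-q)\to\int k_s\,d\Pi .
\]
Theorem U, rescaled to density $\nn$, therefore gives
\begin{equation}\label{useU}
\Delta(s):=\int k_s\,d\Pi-\nn\sum_{p\in\mathcal L\setminus\{0\}}k_s(p)\ge0\qquad\text{for all }s>0 .
\end{equation}
We have $\phi_{2\pi\nn}(y)=2\pi\int_0^\infty\big(\sum_{p\in\mathcal L}k_s(y-p)-\nn\big)\,ds$. Hence, as $T\to\infty$,
\[
\sum_{p\in\mathcal L\setminus\{0\}}G^T(p)+H^T-\nn T\to\frac{h(2\pi\nn)}{2\pi}.
\]
Let $T\to\infty$ in \eqref{Tbound}. We find that $\Xi=\infty$ if $2\pi\nn\ne b$, and that otherwise $\Xi\ge4\pi^2\int_0^\infty\Delta(s)\,ds\ge0$.

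If $\Xi=0$, then $\Delta(s)=0$ for almost every $s$. By the uniqueness theorem for the Laplace transform, the distribution of $|z|$ under $\Pi/\nn$ is that of $\mathcal L\setminus\{0\}$. Let $d$ be the spacing of $\mathcal L$. Almost surely no two points of $\nu$ are closer than $d$, so each point has at most six neighbors at distance $d$. The mean number of such neighbors is six. Hence almost surely every point has exactly six, and they form a regular hexagon. Passing from neighbor to neighbor, we see that $\nu$ contains a copy of $\mathcal L$. The minimal distance leaves no room for further points.
\end{proof}

\begin{proof}[Proof of Remark \ref{remU}]
Theorem U was used only for \eqref{useU}. Without it we still have
\[
\int k_s\,d\Pi+\nn\,k_s(0)=\Ex\big[(k_{s/2}*\nu)(0)^2\big]\ge\nn^2,
\]
so that $\int k_s\,d\Pi\ge[\nn^2-\nn/(4\pi s)]_+$. Insert this in \eqref{Tbound} and let $T\to\infty$. Again $\Xi=\infty$ unless $2\pi\nn=b$, and in that case
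\[
\liminf_{R\to\infty}\bar{\mathcal C}(R)\ge\frac b2\Big(\log\frac2b-1-\gamma_{\rm E}\Big).
\]
This gives $\Xi\ge-0.0399\,b$. The lower bound in \eqref{final} and $\int\rho m\le\Omega$ (in the original units) yield the claim.
\end{proof}

\section{Conclusions and Perspectives}

We have determined the ground state energy in a flat trap up to $o(\Omega)$, throughout the range of velocities in which the bulk contains a vortex lattice. This accuracy is enough to identify the lattice as triangular and to show that the zeros forming it are simple. It also describes how the lattice is squeezed out of the annulus as the third critical speed is approached.

Our argument gives no rate for the remainder. Theorem \ref{lattice} is local: it allows defects on a set of vanishing mass, and it does not say how the orientation of the lattice varies across the trap. A varying density cannot be accommodated by a single perfect lattice, so it would be of interest to estimate the number of defects that a minimizer must have. We have also not treated $\Omega\gg1/(\eps^2|\log\eps|)$, which lies in the giant vortex phase, or Dirichlet boundary conditions, for which the density has an additional boundary layer.

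\end{document}
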